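\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\MSp}{\mathrm{MSp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Eh}{\widehat{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\End}{End}
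\DeclareMathOperator{\tr}{tr}

\title[On the chromatic layers of $\MSp$]{On the chromatic layers of $2$-primary symplectic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $v_n$-periodic part of the symplectic cobordism spectrum $\MSp$ at the prime $2$, for every $n \ge 1$. There are three results: (1) $K(n)$-locally, $\MSp$ is a wedge of suspensions of a single spectrum, which for $n \ge 2$ is the twisted cohomology of $\RP^2$ with coefficients in completed Johnson--Wilson theory, (2) the telescope conjecture holds at every height for every $\MSp$-module, and (3) the torsion in $\pi_*\MSp_{K(n)}$ has exponent $2$, and the groups in degrees $3$ mod $4$ vanish. The splitting is detected by regarding the Morava $K$-theory of the summands as functions on a quotient of the stabilizer group, and evaluating at one point. We begin with height one, where the summands are suspensions of $\KO$ and the method is easiest to see.
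\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The usual way to compute a cobordism ring is to split its Thom spectrum into pieces whose homotopy is known. This succeeds for $\mathrm{MO}$, $\mathrm{MSO}$, $\MU$ and $\mathrm{MSpin}$. It has not succeeded for symplectic cobordism. The ring $\MSp_*[1/2]$ is polynomial \cite{Novikov}, but the $2$-primary structure of $\MSp_*$ has been an open problem for sixty years. Ray found an infinite family of indecomposables of order $2$ \cite{Ray}, Kochman computed about a hundred stems \cite{Kochman}, and Botvinnik and Kochman found torsion of every $2$-power order \cite{BK}.

Chromatic homotopy theory extracts from this one problem for each height $n \ge 1$: determine $v^{-1}\MSp_*(X)$, where $X$ is a finite complex of type $n$ with a $v_n$-self map $v$. For $\MU$ the answer is known. Inverting $v$ agrees with $K(n)$-localization \cite{RavenelOrange}, and $\MU_{K(n)}$ is a completed wedge of Johnson--Wilson spectra \cite{BW, HoveySadofsky}. Neither step carries over to $\MSp$ at the prime $2$ for formal reasons. The spectrum is not complex orientable, and the telescope conjecture is false in general for $n \ge 2$ \cite{BHLS}.

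In this paper we solve the periodic problem at all heights. Let $\Eh$ be completed Johnson--Wilson theory of height $n$, on which $C_2$ acts through the formal inverse. Let $S(3\sigma)$ be the $2$-sphere with the antipodal action, and set
$$ \Theta_n := \Map(S(3\sigma)_+, \Eh)^{hC_2}. $$
This spectrum is built from three copies of $\Eh$, one for each cell of $\RP^2$. Our results are the following.
\begin{enumerate}
\item For $n \ge 2$ there is a splitting (Theorem~\ref{thm:split})
$$ \MSp_{K(n)} \simeq \Big( \bigvee_{i=0}^{2^n-2} \bigvee_{\NN} \Sigma^{4i}\Theta_n \Big)_{K(n)}. $$
At height one the summands are $\KO$ and $\Sigma^4\KO$ (Theorem~\ref{thm:height1}).
\item For every $\MSp$-module $Y$ and every $n \ge 1$, we have (Theorem~\ref{thm:telescope})
$$ v^{-1}X \wedge Y \simeq (X \wedge Y)_{K(n)}. $$
\item Consequently, for $n \ge 2$ (Corollary~\ref{cor:periodic}),
$$ v^{-1}\MSp_*(X) \cong \bigoplus_{i=0}^{2^n-2} \bigoplus_{\NN} (\Theta_n)_{*-4i}(X). $$
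\end{enumerate}
The groups $\pi_*\MSp_{K(n)}$ can be read off from (1), and are listed in Corollary~\ref{cor:homotopy}. We do not compute $\MSp_*$ itself. In fact our results show that its higher torsion comes from the way the layers are glued together, since no single layer has an element of order $4$.

The approach to (1) has a parallel in the work of Behrens, Ormsby, Stapleton and Stojanoska on $\TMF \wedge \TMF$ \cite[Secs.~3.5, 7.1]{BOSS}. Following \cite{DH, GHMR}, they regard a smash product of homotopy fixed point spectra as a spectrum of equivariant functions on a coset space of the Morava stabilizer group. They then detect its homotopy by evaluating at points, after passing from open subgroups to the finite stabilizers of those points. We too consider finite stabilizers, in our case those of symplectic orientations. Every such orientation has stabilizer $\{\pm 1\}$ among the strict automorphisms. As a result, a map from $\MSp$ to a wedge of copies of $\Theta_n$ can be tested at a single point of the coset space.

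Several other earlier ideas enter. Our test is a form of the Milnor--Moore argument, which Laures and Schuster \cite{LS} and Tokic \cite{Tokic} have used $K(2)$-locally for string bordism. The appearance of $S(3\sigma)$ goes back to Atiyah \cite{Atiyah}, who showed that its $KR$-theory splits into real and symplectic $K$-theory. The Euler class of a tensor product, which drives the proof of (2), underlies the two-valued formal groups of Buchstaber and Novikov \cite{BN}. The finite $\MSp$-modules in that proof are the cobordism theories with singularities studied by Vershinin \cite{Vershinin} and Botvinnik \cite{Botvinnik}. Baker \cite{Baker} examined the $v_1$-periodic behavior of Ray's elements. At height one, (2) follows from Mahowald's theorem \cite{Mahowald}, and we claim no novelty for (1). We know of no earlier determination of a layer of $\MSp$ of height $n \ge 2$ at the prime $2$.

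\subsection{A tour of the paper}

\subsection*{Section 2} Section 2.1 fixes notation for symplectic orientations and differentiates the Euler class. In Sections 2.2--2.3 we compute the stabilizers of orientations and deduce a criterion for a map out of $\MSp$ to be a $K(n)$-equivalence.

\subsection*{Section 3} We apply the criterion at height one. This serves as a model for the general case.

\subsection*{Section 4} We study $\Theta_n$. Section 4.1 computes its homotopy, Section 4.2 gives it a symplectic orientation, and Section 4.3 identifies its Morava $K$-theory with a module of functions.

\subsection*{Section 5} The orientation of $\Theta_n$ produces a derivation on the Morava $K$-theory of $\MSp$. We analyze it in Section 5.1 and prove the splitting in Section 5.2.

\subsection*{Section 6} We prove the telescope conjecture for $\MSp$-modules. Sections 6.1--6.2 construct finite $\MSp$-modules with few self maps of odd degree. Section 6.3 shows that their endomorphism rings become complex orientable after inverting $v_n$. This section uses only Section 2.1, except in its final corollary.

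\subsection{Notation and conventions}

All spectra are $2$-local. Let $k = \FF_{2^n}$, let $E$ be the Lubin--Tate spectrum of the height $n$ Honda formal group over $k$, and put $K_* = E_*/\m = k[u^{\pm 1}]$. The extended stabilizer group is
$$ \GG = \MS^+ \rtimes \Phi, \qquad \Phi = k^\times \rtimes \mathrm{Gal}(k/\FF_2), $$
where $\MS^+$ is the pro-$2$ group of strict automorphisms. The subgroup $C_2 = \{\pm 1\}$ of $\MS^+$ is central in $\GG$, and we write
$$ H = \MS^+/C_2. $$
We take $\Eh = E^{h\Phi}$. Its coefficient ring is the completion of $\ZZ_{(2)}[v_1, \ldots, v_{n-1}, v_n^{\pm 1}]$ at $I_n = (2, v_1, \ldots, v_{n-1})$, and $-1$ acts on $\Eh_{2i}$ by $(-1)^i$. The graded field $K_*$ is a $\Phi$-Galois extension of $K(n)_* = \Eh_*/I_n = \FF_2[v_n^{\pm 1}]$.

We call a spectrum $Y$ \emph{even} if $\pi_*(E \wedge Y)_{K(n)}$ is the $\m$-completion of a free $E_*$-module on generators of even degree. In that case $K_*Y$ denotes the reduction of this module mod $\m$, which is a discrete $\GG$-module. A map of even spectra is a $K(n)$-equivalence if and only if it is an isomorphism on $K_*$. From Section 2.2 through Section 5, smash products and wedges are implicitly $K(n)$-localized.

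\section{Symplectic orientations and the stabilizer group}

\subsection{Symplectic orientations}

Let $\xi$ be the tautological quaternionic line bundle on $\HP^\infty$, and let $\zeta \in \MSp^4(\HP^\infty)$ be its Euler class. A \emph{symplectic orientation} of a homotopy commutative ring spectrum $R$ is a class $z \in \widetilde{R}^4(\HP^\infty)$ which restricts to $1$ on $S^4$. Given one, $R^*(\HP^\infty) = R^*[[z]]$, and $R \wedge \MSp$ is the free $R$-module on the monomials in classes $b_i \in R_{4i}\MSp$, $i \ge 1$ \cite[Ch.~16]{Switzer}. These classes are determined by
\begin{equation}\label{eq:zeta}
\zeta = \sum_{i \ge 0} b_i z^{i+1} \in (R \wedge \MSp)^4(\HP^\infty), \qquad b_0 = 1.
\end{equation}

Suppose $R$ has a complex orientation $x$, with formal group law $F$ and inverse $\bar{x} = [-1](x)$. We then take $z = c_2(\xi)$. The pullback of $\xi$ to $\CP^\infty$ is $L \oplus \bar{L}$, and this identifies $R^*[[z]]$ with a subring of $R^*[[x]]$ in which $z = x\bar{x}$.

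Let $\ep$ be the Euler class of $L$ on $\CP^1$, so that $\ep^2 = 0$. The invariant derivation $\partial$ of $R^*[[x]]$ is defined by
$$ h(x +_F \ep) = h(x) + \ep\, \partial h(x). $$
Define a series $c(z)$, with $c(0) = 0$, by the following identity on $\CP^1 \times \HP^\infty$:
\begin{equation}\label{eq:c}
c_2(L \otimes \xi) = (x +_F \ep)(\bar{x} +_F \ep) = z + \ep\, c(z).
\end{equation}

\begin{lem}\label{lem:dz}
We have $c(z) \equiv \partial z \pmod 2$. Moreover, $\partial z$ is the product of $[2](x)$ with a power series whose constant term is $-1$.
\end{lem}

\begin{proof}
The series $\partial z$ is the coefficient of $\ep$ in $(x +_F \ep)(\bar{x} -_F \ep)$. Since $\ep^2 = 0$, this agrees with (\ref{eq:c}) mod $2$.

The class $x + \bar{x} = c_1(\xi)$ is a series $s(z)$. Applying $\partial$ to $x^2 - s(z)x + z = 0$ gives
$$ (x - \bar{x})\, \partial x = (x s'(z) - 1)\, \partial z. $$
The series $\partial x$ has constant term $1$. Also $x - \bar{x}$ is the product of $x -_F \bar{x} = [2](x)$ with a series of constant term $1$.
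\end{proof}

\subsection{The stabilizer of an orientation}

Fix a complex orientation $x$ of $\Eh$. It makes $\MSp$ even, with
$$ A := K_*\MSp = K_*[b_1, b_2, \ldots], \qquad \cA := A^\Phi = K(n)_*[b_1, b_2, \ldots]. $$
An element $g \in \MS^+$ acts on $A[[x]]$, the reduction mod $\m$ of $(E \wedge \MSp)^*(\CP^\infty)$. It fixes $K_*$ and $\zeta$, and sends $x$ to a series $\gamma_g(x) \in K_*[[x]]$. The assignment $g \mapsto \gamma_g$ is a bijection onto the strict automorphisms of $F$ over $K_*$, and $\gamma_{-1}(x) = \bar{x}$.

The element $-1$ fixes both $z$ and $\zeta$, so by (\ref{eq:zeta}) it fixes each $b_i$. Therefore $H$ acts on $A$. A \emph{point} will mean a ring homomorphism from $A_0$ to an algebraically closed field.

\begin{lem}\label{lem:free}
The group $H$ acts freely on the set of points.
\end{lem}

\begin{proof}
Let $\chi: A_0 \to \Omega$ be a point, extended to $A = A_0[u^{\pm 1}]$ by $u \mapsto 1$. Let $\zeta_\chi \in \Omega[[x]]$ be the image of $\zeta$. Suppose that $g \in \MS^+$ fixes $\chi$. Applying $\chi$ to the equation $g\zeta = \zeta$ gives
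$$ \zeta_\chi(\gamma_g(x)) = \zeta_\chi(x). $$
Thus $\gamma_g$ defines an automorphism of $\Omega((x))$ over $\Omega((\zeta_\chi))$. The series $\zeta_\chi$ has order $2$, so this extension has degree $2$. The series $x$ and $\bar{x}$ give two such automorphisms, and they are distinct because $[2](x) \ne 0$. Hence $g = \pm 1$.
\end{proof}

We now pass from the stabilizers of points to open subgroups. We use the following fact \cite[Ch.~V, \S 2.2]{Bourbaki}. If a finite group $U$ acts on a commutative ring $R$, then $R$ is integral over $R^U$, and two homomorphisms from $R$ to a field which agree on $R^U$ differ by an element of $U$. By compactness, the same holds when $U$ is profinite and $R$ is discrete.

\begin{lem}\label{lem:trace}
For every open normal subgroup $U$ of $H$, there is an element $a \in A_0^U$ with $\sum_{g \in H/U} ga = 1$. Consequently $H^1(H; A) = 0$.
\end{lem}

\begin{proof}
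The image of the trace $A_0^U \to A_0^H$ is an ideal. If it is proper, it is killed by a homomorphism from $A_0^H$ to an algebraically closed field, and this extends to a point $\chi$. Then
$$ \sum_{g \in H/U} \chi \circ g = 0 \quad \text{on } A_0^U. $$
If $\chi g$ and $\chi g'$ agree on $A_0^U$, then $\chi g' = \chi g h$ for some $h \in U$, and $g' = gh$ by Lemma~\ref{lem:free}. So the terms of the sum are distinct ring homomorphisms. This contradicts Dedekind's theorem on the independence of characters, and $a$ exists.

A continuous cocycle $\phi: H \to A$ is inflated from a cocycle $H/U \to A^U$ for some $U$. The element $y = \sum_{g \in H/U} \phi(g) \cdot ga$ then satisfies $\phi(h) = y - hy$ for all $h$.
\end{proof}

\subsection{Detecting equivalences}

\begin{prop}\label{prop:detect}
Let $Y$ be an even spectrum such that $-1$ acts trivially on $K_*Y$. A map $f: \MSp \to Y$ is a $K(n)$-equivalence if it induces an isomorphism $A^H \to (K_*Y)^H$.
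\end{prop}

\begin{proof}
A nonzero discrete $\FF_2$-representation of the pro-$2$ group $H$ has nonzero invariants. The kernel of $f_*: A \to K_*Y$ has no invariants, so it vanishes. If $C$ is the cokernel, there is an exact sequence
$$ A^H \xrightarrow{\cong} (K_*Y)^H \to C^H \to H^1(H; A). $$
By Lemma~\ref{lem:trace} we have $C^H = 0$, and hence $C = 0$.
\end{proof}

In our applications $K_*Y$ will be a module $\Map^c(H, M)$ of continuous functions, with $H$ acting by translation. Its invariants are the constant functions. So it will suffice to check that the composite
\begin{equation}\label{eq:test}
A^H \xrightarrow{f_*} \Map^c(H, M) \xrightarrow{\mathrm{ev}_1} M
\end{equation}
is an isomorphism.

\section{Motivation: analysis of $\MSp_{K(1)}$}

\emph{In this section $n = 1$, and $K$-theory spectra are $2$-complete.}

Here $E = \Eh = \KU$, and $H = \ZZ_2^\times/\{\pm 1\}$ is topologically generated by the Adams operation $\psi^3$. We have $K_*\KO = \Map^c(H, K_*)$, and evaluation at $1$ is induced by the multiplication $\KU \wedge \KO \to \KU$ \cite{DH}.

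\begin{thm}\label{thm:height1}
There is a $K(1)$-equivalence $\MSp \to \bigvee_\NN (\KO \vee \Sigma^4 \KO)$.
\end{thm}

\begin{proof}
Take $x = u^{-1}(1-L)$. Then $z = u^{-2}(2 - L - \bar{L})$ is the complexification of a symplectic orientation of $\KO$, and
$$ \psi^3 z \equiv z + u^4 z^3 \pmod 2. $$
By (\ref{eq:zeta}), the operation $\psi^3$ fixes $b_1$ and preserves the subring
$$ A' = \FF_2[u^{\pm 4}][b_1, b_2, \ldots] \subset A. $$
Hence $A^H = K_* \otimes_{\FF_2[u^{\pm 4}]} (A')^H$. Choose a basis $\{e_j\}$ of $(A')^H$ over $\FF_2[u^{\pm 4}]$ with degrees $d_j \in \{0,4\}$. Both degrees occur infinitely often, because $(A')^H$ contains the powers of $b_1$. Choose also a graded linear retraction $\lambda: A' \to (A')^H$.

The $\KO$-module $\KO \wedge \MSp$ is free on the monomials $b^I$, and the powers of $u^4$ lift to $\KO_*$. Lifting the coefficients of the elements $\lambda(b^I)$ therefore defines the second map in
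$$ \MSp \to \KO \wedge \MSp \to \bigvee_j \Sigma^{d_j}\KO. $$
For this composite, (\ref{eq:test}) is the restriction of $K_* \otimes \lambda$ to $A^H$, which is the identity. Proposition~\ref{prop:detect} applies.
\end{proof}

For $n \ge 2$ we will replace $\KO$ by $\Theta_n$. The value of a function at $1$ will then have two components, and we will need to control both.

\section{The spectrum $\Theta_n$}

\emph{In this section and the next, $n \ge 2$ and $\Theta = \Theta_n$.}

\subsection{Homotopy groups}

The spectrum $\Theta$ is a $K(n)$-local commutative ring spectrum. Forgetting equivariance gives a ring map
$$ \Theta \to \Eh^{S^2} := \Map(S^2_+, \Eh), \qquad \pi_*\Eh^{S^2} = \Eh_*[\ep]/\ep^2, \quad |\ep| = -2. $$
We refer to the image of a class as its \emph{underlying} class. A class whose underlying class is a unit is itself a unit.

\begin{prop}\label{prop:pi}
There are exact sequences
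$$ 0 \to \Eh_{4i+2} \to \pi_{4i}\Theta \to \Eh_{4i} \to 0, $$
in which the surjection is restriction to a point of $S^2$. The other groups are
$$ \pi_{4i+1}\Theta = \Eh_{4i+2}/2, \qquad \pi_{4i+2}\Theta = \Eh_{4i+4}/2, \qquad \pi_{4i+3}\Theta = 0. $$
\end{prop}

\begin{proof}
The cells of $\RP^2$ give a spectral sequence $H^s(\RP^2; \Eh_t) \Rightarrow \pi_{t-s}\Theta$. For $t \equiv 0 \pmod 4$ the coefficients are constant, and the groups for $s = 0,1,2$ are $\Eh_t$, $0$, $\Eh_t/2$. For $t \equiv 2 \pmod 4$ they are twisted by the sign, and the groups are $0$, $\Eh_t/2$, $\Eh_t$. Since $t$ is even and $s \le 2$, there are no differentials.
\end{proof}

In particular $v_n^2$ lifts to a class $\upsilon \in \pi_{4(2^n-1)}\Theta$. As $n \ge 2$, the ring $K(n)_*$ vanishes in degree $4(2^n-1)+2$. So the underlying class of $\upsilon$ is $v_n^2$ mod $I_n$, with no multiple of $\ep$, and $\upsilon$ is a unit.

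\subsection{The symplectic orientation}

By Hahn and Shi \cite{HahnShi}, the spectrum $E$ with its action of $C_2$ has a Real orientation $x_E$. The transfer $\tr: E \to \Eh$ is $C_2$-equivariant and $\Eh$-linear. Choose $a \in W(k)$ whose trace over $\Phi$ is a unit. Since $a$ lifts to $\pi_0 E^{hC_2}$, the class $\tr(a)^{-1}\tr(a x_E)$ is a Real orientation of $\Eh$. We take its underlying class as our orientation $x$. Real vector bundles of rank $r$ now have Thom classes of degree $r + r\sigma$, refining their complex Thom classes \cite[Sec.~2]{HuKriz}.

Let $\delta(z) \in K(n)_*[[z]]$ be the reduction of $c(z)$. By Lemma~\ref{lem:dz},
\begin{equation}\label{eq:delta}
\delta(z) = \partial z = v_n z^{2^{n-1}} + \text{higher terms}.
\end{equation}

\begin{prop}\label{prop:orient}
There is a symplectic orientation $z'$ of $\Theta$ whose underlying class is $z + \ep\,\delta(z)$ mod $I_n$.
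\end{prop}

\begin{proof}
Regard $S(3\sigma)$ as the sphere of unit imaginary quaternions. Right multiplication by $q \in S(3\sigma)$ is a complex structure on $\xi$. This makes the pullback of $\xi$ to $S(3\sigma) \times \HP^\infty$ a complex bundle of rank $2$. The involution $(q,y) \mapsto (-q,y)$ is conjugate linear, so the bundle is Real.

The zero section identifies its Thom space with $S(3\sigma)_+ \wedge \HP^\infty$. Let $e$ be its Thom class, of degree $2 + 2\sigma$. Restricting $e$ to $S^4 \subset \HP^\infty$ gives a class $\omega$ of degree $2\sigma - 2$ on $S(3\sigma)$. It is a unit, because it restricts to $1$ at a point. Thus $z' = \omega^{-1}e$ lies in $\widetilde{\Theta}^4(\HP^\infty)$ and is a symplectic orientation.

If $q = gig^{-1}$ with $g \in Sp(1)$, then $y \mapsto yg$ carries the complex structure $q$ to the complex structure $i$. Changing $g$ by an element of $U(1)$ multiplies this isomorphism by a scalar. Hence the underlying complex bundle on $Sp(1)/U(1) \times \HP^\infty$ is $L^{\pm 1} \otimes \xi$. By (\ref{eq:c}), the underlying classes of $e$ and $\omega$ are $z \pm \ep\, c(z)$ and $1 \pm \ep\, c'(0)$. Finally, $c'(0) \in \Eh_2 \subset I_n$.
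\end{proof}

\subsection{Morava $K$-theory and functions on $H$}

Let $\mu: E \wedge \Theta \to E^{S^2}$ be the $E$-algebra map extending $\Theta \to \Eh^{S^2} \to E^{S^2}$. We abbreviate $M[\ep]/\ep^2$ to $M[\ep]$.

\begin{prop}\label{prop:functions}
The spectrum $\Theta$ is even, and there is an isomorphism
$$ K_*\Theta \cong \Map^c(H, K_*[\ep]) $$
under which $\MS^+$ acts by translation. Evaluation at $1$ is induced by $\mu$.
\end{prop}

\begin{proof}
By \cite{DH} we have
$$ \pi_*(E \wedge \Eh) \cong \Map^c(\GG/\Phi, E_*) = \Map^c(\MS^+, E_*). $$
The action of $g \in \MS^+$ on the factor $E$ is $(g\phi)(h) = g\phi(g^{-1}h)$. The action of $-1$ on the factor $\Eh$ is $\phi(h) \mapsto \phi(-h)$. The multiplication map to $E_*$ is evaluation at $1$.

Since $S(3\sigma)$ is a finite free $C_2$-complex,
$$ E \wedge \Theta \simeq \Map(S(3\sigma)_+, E \wedge \Eh)^{hC_2}. $$
The homotopy groups of the mapping spectrum are $\Map^c(\MS^+, E_*[\ep])$. This is an induced $C_2$-module, because $C_2$ acts freely on $\MS^+$. Hence $\pi_*(E \wedge \Theta)$ is its submodule of invariants. These are the functions with $\phi(-h) = \alpha\phi(h)$, where the antipodal map $\alpha$ sends $\ep$ to $-\ep$.

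A continuous section of $\MS^+ \to H$ identifies this submodule with $\Map^c(H, E_*[\ep])$, so $\Theta$ is even. Mod $\m$, both $\alpha$ and $\MS^+$ act trivially on the values, and the stated description follows.
\end{proof}

\section{The $K(n)$-local splitting}

\subsection{A derivation on $K_*\MSp$}

Let $b'_i \in \pi_{4i}(\Theta \wedge \MSp)$ be the generators attached to $z'$. We use the same symbols for their images in $A[\ep]$, the reduction mod $\m$ of $\pi_*(E^{S^2} \wedge \MSp)$.

Extend $\partial$ to an $A$-linear derivation of $A[[x]]$. Define a $K_*$-linear derivation $D$ of $A$, of degree $2$, by
\begin{equation}\label{eq:D}
\sum_{i \ge 1} (Db_i)\, z^{i+1} = \partial\zeta = \delta(z)\frac{d\zeta}{dz}.
\end{equation}
This makes sense because $\delta(z)$ is divisible by $z^2$. The derivation preserves $\cA$, so it commutes with $\Phi$.

By Proposition~\ref{prop:orient},
$$ \sum_i b_i z^{i+1} = \zeta = \sum_i b'_i (z + \ep\,\delta(z))^{i+1} $$
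in $A[\ep][[z]]$. Therefore $b_i = b'_i + \ep\, Db_i$. For any polynomial $a = a(b) \in A$ it follows that
\begin{equation}\label{eq:taylor}
a(b) = a(b') + \ep\, (Da)(b').
\end{equation}

\begin{lem}\label{lem:D}
Let $\cA^+ = \cA \cap A^H$, and let $N$ be the kernel of $D$ on $\cA^+$.
\begin{enumerate}
\item The derivation $D$ commutes with $H$, and $D^2 = 0$.
\item There is an element $t \in \cA^+_{-2}$ with $Dt = 1$, and $\cA^+ = N \oplus tN$.
\item In each even degree, $N$ has countably infinite dimension over $\FF_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $D$ act on $A[[x]]$ coefficientwise. It is then the unique continuous $K_*[[x]]$-linear derivation with $D\zeta = \partial\zeta$. Each $g \in \MS^+$ fixes $\zeta$ and preserves $K_*[[x]]$. It also commutes with $\partial$, because $\gamma_g$ is a strict automorphism of $F$. Uniqueness gives $gDg^{-1} = D$.

In characteristic $2$, the square $\partial^2$ is again an invariant derivation. So it is a multiple of $\partial$ by an element of $K(n)_2 = 0$. Since $D$ commutes with $\partial$, we get $D^2\zeta = \partial^2\zeta = 0$. Hence the derivation $D^2$ vanishes.

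(2) Put $l = 2^{n-1} - 1 \ge 1$. By (\ref{eq:delta}) and (\ref{eq:D}) we have $Db_l = v_n$. Choose an open normal subgroup $U$ of $H$ fixing $b_l$, and take $a$ as in Lemma~\ref{lem:trace}. The element
$$ t_0 = \sum_{g \in H/U} g(a^2 v_n^{-1} b_l) $$
is $H$-invariant. Since $D$ kills squares, $Dt_0 = \sum_g (ga)^2 = 1$.

Choose $a_0 \in k$ with $\sum_{\varphi \in \Phi} \varphi a_0 = 1$, and put $t = \sum_{\varphi \in \Phi} \varphi(a_0 t_0)$. As $\Phi$ normalizes $\MS^+$, we have $t \in \cA^+$, and $Dt = 1$. Every $y \in \cA^+$ can be written as $(y + tDy) + tDy$, where $y + tDy$ and $Dy$ lie in $N$. Applying $D$ shows that $N \cap tN = 0$.

(3) Let $r$ be the square of the product of the elements in the $H$-orbit of $b_1$. This orbit is finite and is permuted by $\Phi$, so $r \in N$. The polynomial $r$ is not constant, so its powers are linearly independent over $K(n)_*$. Its degree is a power of $2$. Hence these powers meet every even residue class mod $|v_n| = 2(2^n-1)$ infinitely often. Finally, $\cA$ is countable.
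\end{proof}

\subsection{Construction of the splitting}

\begin{thm}\label{thm:split}
For $n \ge 2$ there is a $K(n)$-equivalence
$$ f: \MSp \to \bigvee_{i=0}^{2^n-2} \bigvee_\NN \Sigma^{4i}\Theta_n. $$
It factors through the unit map $\MSp \to \Theta_n \wedge \MSp$.
\end{thm}

\begin{proof}
Choose a homogeneous basis $\{e_j\}$ of $N$ over $K(n)_*$. Multiplying by powers of $v_n$, we may assume that the degree $d_j$ of $e_j$ is one of $0, 4, \ldots, 4(2^n-2)$. By Lemma~\ref{lem:D}(3), each of these degrees occurs countably infinitely often. By Lemma~\ref{lem:D}(2), there is a graded $K(n)_*$-linear map $\lambda: \cA \to N$ which is the identity on $N$ and zero on $tN$. We extend it $K_*$-linearly to $A$.

For a monomial $b^I$, write $\lambda(b^I) = \sum_j \lambda_{I,j} e_j$. Each coefficient has degree divisible by $4$, so it is zero or a power of $v_n^2$. Lift it to $\pi_*\Theta$ as zero or as the same power of $\upsilon$. The $\Theta$-module $\Theta \wedge \MSp$ is free on the monomials $(b')^I$, so these lifts define a $\Theta$-module map $\Lambda$. Let $f$ be the composite
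$$ \MSp \to \Theta \wedge \MSp \xrightarrow{\Lambda} Y := \bigvee_j \Sigma^{d_j}\Theta. $$

By Proposition~\ref{prop:functions}, $Y$ is even and
$$ K_*Y = \Map^c(H, M), \qquad M = (K_* \otimes_{K(n)_*} N)[\ep]. $$
The same proposition shows that $\mathrm{ev}_1 \circ f_*$ is induced by
$$ E \wedge \MSp \to E^{S^2} \wedge \MSp \xrightarrow{E^{S^2} \wedge_\Theta \Lambda} E^{S^2} \wedge_\Theta Y. $$
Mod $\m$, the first map is the inclusion $A \subset A[\ep]$. The second is $K_*[\ep]$-linear. It sends $(b')^I$ to $\lambda(b^I)$, because the underlying class of $\upsilon$ is $v_n^2$ mod $\m$. By (\ref{eq:taylor}) we conclude that
$$ \mathrm{ev}_1 f_*(a) = \lambda(a) + \ep\, \lambda(Da). $$

For $y_0, y_1 \in N$, this formula sends $y_0 + ty_1$ to $y_0 + \ep y_1$. The subspace $A^H$ is stable under $\Phi$, so $A^H = K_* \otimes_{K(n)_*} \cA^+$ by Galois descent. Lemma~\ref{lem:D}(2) now shows that (\ref{eq:test}) is an isomorphism, and Proposition~\ref{prop:detect} applies.
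\end{proof}

Let $P_*$ be the $I_n$-completion of the free $\Eh_*$-module with countably infinitely many generators in each of the degrees $0, 4, \ldots, 4(2^n-2)$.

\begin{cor}\label{cor:homotopy}
For $n \ge 2$, the group $\pi_{4i}\MSp_{K(n)}$ is an extension of $P_{4i}$ by $P_{4i+2}$, and
$$ \pi_{4i+1}\MSp_{K(n)} \cong P_{4i+2}/2, \qquad \pi_{4i+2}\MSp_{K(n)} \cong P_{4i+4}/2. $$
For every $n \ge 1$, we have $\pi_{4i+3}\MSp_{K(n)} = 0$, all torsion in $\pi_*\MSp_{K(n)}$ is killed by $2$, and any product of three torsion elements is zero.
\end{cor}

\begin{proof}
For $n \ge 2$, the groups are computed by the proof of Proposition~\ref{prop:pi}, with $\Eh$ replaced by $\bigvee_j \Sigma^{d_j}\Eh$. For products, Theorem~\ref{thm:split} shows that the ring map
$$ \MSp_{K(n)} \to \Theta \wedge \MSp = \Map(S(3\sigma)_+, \Eh \wedge \MSp)^{hC_2} $$
is injective on homotopy. The target is a twisted cohomology ring of $\RP^2$. A torsion class restricts to zero at a point, because $\pi_*(\Eh \wedge \MSp)$ is torsion-free. As $\RP^2$ is covered by three contractible open sets, a product of three such classes vanishes.

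For $n = 1$, use Theorem~\ref{thm:height1} and the resulting injection into $\pi_*(\KO \wedge \MSp)$. There every torsion class is a multiple of $\eta$, and $\eta^3 = 0$.
\end{proof}

\section{Approximating by finite $\MSp$-modules}

\emph{From now on $n \ge 1$, and nothing is implicitly $K(n)$-localized.}

The goal of this section is the following theorem. Its proof rests on the proposition stated after it.

\begin{thm}\label{thm:telescope}
Let $Y$ be an $\MSp$-module, and let $X$ be a finite complex of type $n$ with a $v_n$-self map $v$. Then the natural map
$$ v^{-1}X \wedge Y \to (X \wedge Y)_{K(n)} $$
is an equivalence. Equivalently, $Y_{T(n)} \simeq Y_{K(n)}$.
\end{thm}

\begin{prop}\label{prop:Z}
For every $m \ge 1$ there is a finite $\MSp$-module $Z$ with the following properties.
\begin{enumerate}
\item An $\MSp$-module $M$ is zero whenever $M \wedge_{\MSp} Z$ is zero.
\item We have $\pi_d \End_{\MSp}(Z) = 0$ for all odd $d$ with $0 < d < 2m$.
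\end{enumerate}
\end{prop}

\subsection{Ray's elements}

We recall the elements of \cite{Ray} in the form we need, with a proof.

\begin{lem}\label{lem:Ray}
For each $i \ge 1$ there is a class $\theta_i \in \pi_{4i-3}\MSp$ and an $\MSp$-module map $\MSp/\theta_i \to \MU$ extending the unit, which sends the top cell to a polynomial generator of $H_*(\MU; \FF_2)$.
\end{lem}

\begin{proof}
Scalar multiplication $U(1) \times Sp(1) \to U(2)$ restricts to $C_2 \times Sp(1) \to Sp(1)$. The complex and symplectic Euler classes therefore give a map of pairs of spectra
$$ \big(\Sigma^\infty_+(BU(1) \times \HP^\infty),\ \Sigma^\infty_+(BC_2 \times \HP^\infty)\big) \to (\Sigma^4\MU, \Sigma^4\MSp). $$
The cofiber of $BC_2 \to BU(1)$ is the Thom space of $L^2$. Restricting to its bottom cell $S^2$, we obtain a class
$$ \sum_i \vartheta_i \zeta^i \in (\MU/\MSp)^2(\HP^\infty), \qquad \vartheta_i \in \pi_{4i-2}(\MU/\MSp). $$
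Let $\theta_i$ be the boundary of $\vartheta_i$. Then $\vartheta_i$ defines a map $\MSp/\theta_i \to \MU$. In integral homology, the top cell goes to the Hurewicz image of $\vartheta_i$ in
$$ H_{4i-2}(\MU/\MSp) = H_{4i-2}\MU. $$

The inclusion of $\CP^1$ in the Thom space of $L^2$ has degree $\pm 2$ on the bottom cell. So by (\ref{eq:c}), the class $\pm 2\vartheta_i$ is the image of the coefficient $\kappa_i \in \pi_{4i-2}\MU$ of $z^i$ in $c(z)$.

Write $H_*\MU = \ZZ_{(2)}[a_1, a_2, \ldots]$, so that the Hurewicz image of $x$ is $f(y) = y + \sum_j a_j y^{j+1}$, with $y$ the ordinary Chern class. The Hurewicz images of $z$ and $c(z)$ are $f(y)f(-y)$ and
$$ f'(y)f(-y) + f(y)f'(-y) \equiv -\sum_{j \text{ odd}} 2j\, a_j y^{j+1} \quad \text{mod decomposables}. $$
Hence $\kappa_i$ has Hurewicz image $\pm 2(2i-1)a_{2i-1}$ mod decomposables. That of $\vartheta_i$ is then an odd multiple of $a_{2i-1}$ mod decomposables.
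\end{proof}

\subsection{A filtration with gaps}

In this subsection, smash products are taken over $\MSp$. Put
$$ Z_m = \MSp/\theta_1 \wedge \MSp/\theta_2 \wedge \MSp/\theta_4 \wedge \cdots \wedge \MSp/\theta_{2^{m-1}}, \qquad Z_\infty = \varinjlim_m Z_m. $$
The next lemma is a weak form of a theorem of Vershinin \cite{Vershinin}.

\begin{lem}\label{lem:even}
The homotopy of $Z_\infty$ is concentrated in even degrees.
\end{lem}

\begin{proof}
For each $i \ge 1$ we choose a module $W_i$, with cells in dimensions $0$ and $2i$, and a map $W_i \to \MU$ extending the unit. If $i = 2^r - 1$, we take $W_i = \MSp/\theta_{2^{r-1}}$ and the map of Lemma~\ref{lem:Ray}. Otherwise we take $W_i = \MSp \vee \Sigma^{2i}\MSp$, mapping the top cell to a polynomial generator of $\pi_{2i}\MU$. By the theorem of Milnor and Novikov \cite[Ch.~20]{Switzer}, its Hurewicz image is a polynomial generator of $H_*(\MU;\FF_2)$.

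The top cells thus give a full set of polynomial generators of $H_*(\MU;\FF_2)$. The ring $H_*(\MSp;\FF_2)$ maps isomorphically onto the subring of squares, since $f(y)f(-y) \equiv f(y)^2 \pmod 2$. Over that subring, the square-free monomials in the generators form a basis. Therefore the product map
$$ \bigwedge_{i \ge 1} W_i \to \MU $$
is an isomorphism on mod $2$ homology. Both sides are connective of finite type, so it is an equivalence. It follows that $Z_\infty$ is a retract of $\MU$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
We take $Z = Z_m$.

(1) The ring $\MU_*\MSp$ is concentrated in even degrees, so each $\theta_i$ is nilpotent by the nilpotence theorem \cite[Thm.~1]{DHS}. If $M/\theta_i = 0$, then $\theta_i$ acts on $M$ both invertibly and nilpotently, and $M = 0$. Apply this $m$ times.

(2) The cells of $Z_m$ have even dimensions, the largest being
$$ \sum_{r=1}^m (2^{r+1} - 2) = 2^{m+2} - 4 - 2m. $$
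The remaining cells of $Z_\infty$ have dimension at least $2^{m+2} - 2$. By Lemma~\ref{lem:even}, we get $\pi_j Z_m = 0$ for odd $j \le 2^{m+2} - 5$.

The group $\pi_d\End_{\MSp}(Z_m)$ has a finite filtration by subquotients of the groups $\pi_{d+e}Z_m$, where $e$ runs over the dimensions of the cells. If $d$ is odd and $d \le 2m-1$, then $d+e$ is odd and at most $2^{m+2} - 5$. So all of these groups vanish.
\end{proof}

\subsection{Complex orientations after inverting $v_n$}

The following two lemmas are standard. We include proofs because our rings are not commutative.

\begin{lem}\label{lem:unit}
Let $R$ be an associative ring spectrum. If $w \in \pi_*R$ becomes a unit in $\MU_*R$, then $w$ is a unit.
\end{lem}

\begin{proof}
Let $M$ be the cofiber of right multiplication by $w$. It is a left $R$-module with $\MU \wedge M = 0$. The ring spectrum $\End_R(M)$ is built from two suspensions of $M$, so it is also $\MU$-acyclic. By \cite[Thm.~1]{DHS} its unit is nilpotent, and hence $M = 0$.
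\end{proof}

\begin{lem}\label{lem:retract}
Let $R$ be an associative ring spectrum with a class in $\widetilde{R}^2(\CP^\infty)$ which restricts to $1$ on $\CP^1$. Then $R$ is a retract of $R \wedge \MU$.
\end{lem}

\begin{proof}
The powers of the class give $R$-linear equivalences
$$ R \wedge \CP^r_+ \to \bigvee_{i \le r} \Sigma^{2i}R, $$
as one checks cell by cell. So each cell of $\CP^\infty$ is represented by a class in $R_*\CP^\infty$. Push these classes forward along $\Sigma^{-2}\CP^\infty \to \MU$. The ordered monomials in their images represent a basis for the cells of $\MU$. By induction over the skeleta, they form a basis of the $R$-module $R \wedge \MU$, and this basis contains $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:telescope}]
Let $m = 2^n$, choose $Z$ as in Proposition~\ref{prop:Z}, and put
$$ B = \End_{\MSp}(Z), \qquad T = v^{-1}X \wedge DX. $$
Both are associative ring spectra, since $T$ is the finite localization $L_n^f$ of $\End(X)$. In $\MU_*T$ the ideal $I_n$ is nilpotent and $v_n$ is a unit \cite{HopkinsSmith}. We will construct a complex orientation of $B \wedge T$.

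By Proposition~\ref{prop:Z}(2), the top cell of $\CP^m$ is a permanent cycle in the Atiyah--Hirzebruch spectral sequence for $B_*(\CP^m)$. Choose a class $\beta \in B_{2m}(\CP^m)$ which it detects. For a complex line bundle $L$, write $\zeta(L)$ for the symplectic Euler class of $L \oplus \bar{L}$. Consider
$$ \zeta(L_1 \otimes L_2) - \zeta(L_2) \in \widetilde{\MSp}{}^4(\CP^\infty \wedge \CP^m_+), $$
where $L_1$ and $L_2$ are the tautological bundles on the two factors. Its slant product with $\beta$ is a class
$$ y \in \widetilde{B}^{4-2m}(\CP^\infty). $$
Let $w \in \pi_{2m-2}B$ be the restriction of $y$ to $\CP^1$.

We compute the image of $w$ in $\MU_*B$. In $(\MU \wedge \MSp)$-cohomology, the displayed class restricts on $\CP^1 \wedge \CP^m_+$ to
$$ \zeta(x +_F \ep) - \zeta(x) = \ep\, \partial\zeta. $$
The series $d\zeta/dz$ has constant term $1$, so Lemma~\ref{lem:dz} gives
$$ \partial\zeta = \frac{d\zeta}{dz}\,\partial z \equiv v_n x^m \pmod{I_n,\ x^{m+1}}. $$
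The image of $\beta$ in $(\MU \wedge B)_*(\CP^m)$ pairs to $1$ with $x^m$. Therefore
$$ w \equiv v_n \pmod{I_n \cdot \MU_*B}. $$

The image of $\MU_*$ is central in $\MU_*(B \wedge T)$. In that ring, $w$ is thus the sum of the unit $v_n$ and an element of a nilpotent ideal, so it is a unit. By Lemma~\ref{lem:unit}, $w$ is a unit in $\pi_*(B \wedge T)$. The class $w^{-1}y$ restricts to $1$ on $\CP^1$. By Lemma~\ref{lem:retract}, the spectrum $B \wedge T$ is a retract of $B \wedge T \wedge \MU$.

Let $C$ be the fiber of $S \to L_nS$. The localization and smash product theorems \cite[Thms.~7.5.2, 7.5.6]{RavenelOrange} state, respectively, that $\BP \wedge L_nX \simeq v_n^{-1}\BP \wedge X$ and that $L_n$ is smashing. They give
$$ \MU \wedge v^{-1}X \wedge C = 0, $$
and hence $B \wedge T \wedge C = 0$. The spectrum $Z \wedge v^{-1}X$ is a module over $B \wedge T$, so $Z \wedge v^{-1}X \wedge C = 0$. Proposition~\ref{prop:Z}(1) now gives
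$$ \MSp \wedge v^{-1}X \wedge C = 0. $$

Any $\MSp$-module $Y$ is a retract of $\MSp \wedge Y$. So $v^{-1}X \wedge Y \wedge C = 0$, which says that $v^{-1}X \wedge Y$ is $E(n)$-local. Since $X \to v^{-1}X$ is an $E(n)$-equivalence and $X$ has type $n$, we conclude that
\[ v^{-1}X \wedge Y \simeq L_n(X \wedge Y) \simeq (X \wedge Y)_{K(n)}. \qedhere \]
\end{proof}

\begin{cor}\label{cor:periodic}
Let $n \ge 2$, and let $X$ be a finite complex of type $n$ with a $v_n$-self map $v$. There is an isomorphism, natural in $X$,
$$ v^{-1}\MSp_*(X) \cong \bigoplus_{i=0}^{2^n-2} \bigoplus_{\NN} (\Theta_n)_{*-4i}(X). $$
\end{cor}

\begin{proof}
Combine Theorems~\ref{thm:split} and \ref{thm:telescope}. No completion is needed, because a wedge of suspensions of $\Theta_n$ is $E(n)$-local, and so its smash product with $X$ is $K(n)$-local.
\end{proof}

\begin{rmk}
Let $\alpha \in \MSp_*$ have order $4$. Such elements exist by \cite{BK}. By Corollary~\ref{cor:homotopy} and Theorem~\ref{thm:telescope}, the nonzero class $2\alpha$ maps to zero in $\pi_*\MSp_{T(n)}$ for every $n \ge 1$. Thus the map
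$$ \MSp_* \to \prod_{n \ge 1} \pi_*\MSp_{T(n)} $$
is not injective, even on torsion. A computation of $\MSp_*$ along these lines would require the maps which attach the layers to one another, and we have not determined these.
\end{rmk}

\end{document}
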